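\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Small Doubling in Zoom-Ins and the Complexity of 2-to-2 Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The 2-to-2 Games Theorem is proved by a reduction whose degree grows as the soundness $\delta$ decreases. Subexponential algorithms show that some growth is necessary. They find a labeling of value $\delta$ in time $\exp(n^{\beta})$, where $\beta$ is an inverse power of $\log(1/\delta)$.

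We improve this exponent exponentially, to $\beta=O(\delta^{1/60})$, for games with affine constraints over $\F_2$. This is the class for which the 2-to-2 Games Theorem was proved. Our algorithm needs completeness $1-o(1/\log n)$, a regime in which the problem is still NP-hard under randomized reductions. If 3SAT requires time $\exp(n^{\Omega(1)})$, then the optimal exponent in this regime lies between $2^{-O(\log^3(1/\delta))}$ and $O(\delta^{1/60})$, so it is quasi-polynomial in $\delta$.

The algorithm rests on a structure theorem for arbitrary families of subspaces on $n$ vectors: after zooming in on $j$ random vectors, the family is essentially spanned by $n^{2^{-\Omega(j)}}$ vectors. We prove a noise-tolerant form of this statement by adapting the proof of the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}

A 2-to-2 game is a system of binary constraints in which each label of one endpoint is compatible with at most two labels of the other. Khot \cite{Kho} conjectured that, for every $\delta>0$, it is NP-hard to tell nearly satisfiable games of this kind from games of value below $\delta$. The conjecture was proved in the sequence of works \cite{KMS1,DKKMS,BKS,KMS2}, and the hard instances have affine constraints over $\F_2$. Recent preprints establish versions with perfect completeness \cite{FMW,OAI2} and the Unique Games Conjecture itself \cite{OAI1}.

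These results leave open how much time the problem takes. Building on Arora, Barak and Steurer \cite{ABS}, Steurer \cite{Ste} showed that in a satisfiable $d$-to-$1$ game one can find a labeling of value $d^{-\mathrm{poly}(1/\beta)}$ in time $\exp(n^\beta)$. A polynomial blow-up is therefore inherent in reductions that pass through such games (see \cite{KM} for a recent instance of this obstacle). But this algorithm only forces the degree of a reduction to be polylogarithmic in $1/\delta$, whereas the reduction of \cite{DKKMS} has degree at least polynomial in $1/\delta$. It was conceivable that a derandomized Grassmann or shortcode test would close this exponential gap.

In this paper we show that, for affine games with small completeness error, it is the algorithm that can be improved.

\subsection{Our Results}

\begin{itemize}
\item We give an algorithm that finds a labeling of value $\delta$ in time $\exp(n^{O(\delta^{1/60})})$, in any affine 2-to-2 game of value $1-o(1/\log n)$. To our knowledge, this is the first exponent that is polynomial in $\delta$.
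\item We derive it from a theorem on zoom-ins in arbitrary families of subspaces over $\F_2$.
\item We track the parameters of the known reduction, and find that the exponent cannot be smaller than quasi-polynomial in $\delta$.
\end{itemize}

\subsection{Affine Games}

All logarithms are to base $2$, and all vector spaces are finite and over $\F_2$.

\begin{definition}[Affine game]
An \emph{affine game of deficiency $b$} has a set of vertices and a multiset $E$ of edges, each joining two distinct vertices.
\begin{itemize}
\item Each vertex $v$ has a vector space $X_v$ of \emph{forms} and a nonempty set $\Sigma_v\subseteq X_v^*$ of \emph{labels}.
\item Each edge $e=(u,v)$ has a vector space $X_e$, a functional $c_e\in X_e^*$, and injective linear maps $\iota_e:X_e\to X_u$ and $\iota'_e:X_e\to X_v$ whose images have codimension at most $b$.
\end{itemize}
A labeling $\sigma$ satisfies $e$ if $\sigma_u(\iota_ex)+\sigma_v(\iota'_ex)=c_e(x)$ for all $x\in X_e$. Its \emph{value} is the fraction of edges it satisfies, and the value of the game is the maximum over labelings. The \emph{size} of the game is $n=|E|+\sum_v|X_v|$.
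\end{definition}

Each label is compatible with at most $2^b$ labels across an edge. When $b=1$ we speak of an \emph{affine 2-to-2 game}. The Grassmann and shortcode consistency tests have this form. We assume nothing about the constraint graph, and the label sets $\Sigma_v$ need not be affine.

\subsection{Zoom-Ins and Dimension}

To \emph{zoom in} on vectors $x_1,\dots,x_j$ is to restrict attention to the subspaces that contain them. A hyperplane of a space contains $j$ random vectors of that space with probability $2^{-j}$, so zooming in costs a factor of about $2^{-j}$ in the value of a 2-to-2 game. We show that the subspaces that remain are essentially spanned by very few vectors, whose values an algorithm can guess.

In a game that is only nearly satisfiable, forms are identified only approximately. We record this with a \emph{norm} on a vector space $G$, by which we mean a function $\norm{\cdot}:G\to[0,1]$ with $\norm{0}=0$ and $\norm{g+g'}\le\norm{g}+\norm{g'}$. Given a size parameter $n$ and a set $T\subseteq G$, put
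\[
\norm{g}_T=\min_{B\subseteq T}\Big(\Big\lVert g+\sum_{y\in B}y\Big\rVert+\frac{|B|}{\log n}\Big).
\]
This is again a norm, and it can only decrease as $T$ grows. It is small when $g$ is close to a sum of few elements of $T$.

\subsection{Formal Statements}

We begin with the structure theorem.

\begin{theorem}[Zoom-ins have low dimension]\label{thm:zoom}
For every integer $t\ge1$ there are $r>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $G$ be a vector space with a norm, and let $\Phi\subseteq G$ have at most $n$ elements. Let $W\subseteq\Phi$ be a random subspace with any distribution, and let $s:\Phi\to\Phi$ satisfy $\norm{y+s(y)}\le r$ for all $y$.

Put $j=60t$. Given $W$, draw $x,x_1,\dots,x_j$ independently and uniformly from $W$, and let $S=(s(x_1),\dots,s(x_j))$. Then there are sets $T(S)\subseteq\Phi$ of size at most $n^{60\cdot2^{-t}}$ such that
\[
\Pr\big[\norm{x}_{T(S)}>1/20\big]\le 1/20 .
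\]
\end{theorem}

Our main result is the algorithm that this yields.

\begin{theorem}[Algorithm]\label{thm:alg}
For all integers $b,t\ge1$ there are $\kappa>0$ and a randomized algorithm with the following guarantee. Given an affine game of deficiency $b$, size $n$ and value at least $1-\kappa/\log n$, it runs in time $\exp(O(n^{61\cdot2^{-t}}))$ and, with probability at least $2/3$, finds a labeling of value at least $2^{-60bt-3}$.
\end{theorem}

In the other direction we have a quantitative form of the 2-to-2 Games Theorem. An instance of 3LIN is a system of equations over $\F_2$, each in three distinct variables.

\begin{theorem}[Reduction]\label{thm:red}
For every $\delta\le1/2$ there are $k=2^{O(\log^3(1/\delta))}$ and a polynomial-time reduction from 3LIN instances with $m$ equations to affine 2-to-2 games of size $O_\delta(m^k)$. Instances of value at least $1-\varepsilon$ are mapped to games of value at least $1-k\varepsilon$. Instances of value at most $3/4$ are mapped to games of value less than $\delta$.
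\end{theorem}

\begin{corollary}\label{cor:main}
Let $\beta(\delta)$ be the infimum of those $\beta$ for which a randomized algorithm can, in time $\exp(O(n^\beta))$, distinguish affine 2-to-2 games of value at least $1-(\log n)^{-3/2}$ from those of value less than $\delta$. Then $\beta(\delta)=O(\delta^{1/60})$. If for some $\alpha>0$ there is no randomized algorithm for 3SAT with running time $\exp(O(n^\alpha))$, then $\beta(\delta)\ge2^{-O(\log^3(1/\delta))}$ as $\delta\to0$.
\end{corollary}

\begin{proof}
For the upper bound, take $b=1$ and $t=\lfloor(\log(1/\delta)-3)/60\rfloor$ in Theorem~\ref{thm:alg}. If this gives $t<1$, use exhaustive search. For the lower bound, Harsha, Khot, Lee and Thiruvenkatachari \cite{HKLT} show that for every constant $c$ it is NP-hard, under randomized reductions, to distinguish 3LIN instances of value at least $1-(\log m)^{-c}$ from those of value at most $1/2+(\log m)^{-c}$. Take $c=2$ and apply Theorem~\ref{thm:red}.
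\end{proof}

\subsection{Discussion}

\paragraph{Why the decay is exponential.}
Suppose first that $s$ is the identity and that every nonzero vector has norm $1$. Let $\mathsf e$ be the entropy of $x$. After zooming in on a suitable number of vectors, at most $60$, two further vectors $x,w\in W$ have mutual information at most $\mathsf e/60$. The vector $x+w$ has the same distribution as $x$ and $w$. The entropic Balog--Szemer\'edi--Gowers lemma then says that this distribution has small doubling. By the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}, it has entropy only a small multiple of $\mathsf e/60$ modulo a subspace of low dimension. We pass to the quotient and repeat. Each round halves the entropy and uses a constant number of vectors.

For a general norm the short vectors do not form a subspace, so there is no quotient in which to apply \cite{GGMT}. We instead define an entropy that ignores short vectors, and rerun the needed part of their proof for it.

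The rate in Theorem~\ref{thm:zoom} is optimal up to the constants $60$. Let $\Phi$ consist of the vectors of weight at most $k=2^{j+2}$ in $\F_2^m$, and let $W$ be a random coordinate subspace of dimension $k$. With probability at least $1-e^{-2}$, the vector $x$ uses a coordinate that none of $x_1,\dots,x_j$ uses. Hence $T(S)$ needs $\Omega(m/k)=n^{\Omega(2^{-j})}$ elements.

\paragraph{Earlier ideas that we use.}
Zoom-ins come from \cite{KMS1,DKKMS}. They were used in algorithms for unique games on structured graphs in \cite{BBKSS,BM}. The pigeonhole argument over conditionings is as in \cite{BRS}.

In Section~\ref{sec:zoom}, Lemma~\ref{lem:bsg} is a form of Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}. Lemma~\ref{lem:dec} is a symmetric version of the argument of \cite{GGMT}, with its sums, fibres and endgame. Lemma~\ref{lem:cover} is modeled on Chang's covering lemma \cite{Cha}. Measuring entropy in units of $\log n$ along a sequence follows the use of coarse dimension in \cite{Hru}.

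In Section~\ref{sec:alg}, turning a relaxation into edge lengths and partitioning the resulting metric follows \cite{Tre,GT}. Section~\ref{sec:red} contains no new idea. It is the reduction of \cite{DKKMS} in the shortcode form of \cite{BKS}, with the bounds of \cite{EKL} and with a Fourier decoding of the kind used in \cite{OAI1}.

\paragraph{What we do not prove.}
Theorem~\ref{thm:alg} needs affine constraints, and it needs completeness error $\kappa/\log n$ rather than a small constant. In particular, it does not improve on \cite{ABS} for unique games of value $1-\varepsilon$. The constant $\kappa$ comes from a compactness argument and is not explicit.

The theorem does constrain every reduction from 3LIN to affine 2-to-2 games that multiplies the completeness error by a constant, as that of \cite{DKKMS} does. Under the hypothesis of Corollary~\ref{cor:main}, such a reduction must have degree $\Omega(\delta^{-1/60})$. It would be interesting to handle constant completeness error and general constraints, and to close the gap in Corollary~\ref{cor:main}.

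\section{Zoom-Ins vs Dimension}\label{sec:zoom}

In this section we prove Theorem~\ref{thm:zoom}. Suppose it fails for some $t$. Then there is a sequence of counterexamples with $n\to\infty$ and $r\to0$. Every object below is a sequence indexed by these counterexamples, and $O(1)$ denotes a bound that is uniform along the sequence. We pass to subsequences finitely many times, without further comment, so that all limits we use exist.

\subsection{Entropy that Ignores Short Vectors}

Let $T$ be a random subset of $\Phi$. For $G$-valued random variables, write $X\approx Q$ if the maximum of $\norm{X+Q}_T$ over the sample space tends to $0$. A \emph{short sum} is a random variable that is always a sum of $O(1)$ elements of $\Phi$. It takes $n^{O(1)}$ values.

We first show that every short sum has an essentially canonical rounding.

\begin{lemma}[Names]\label{lem:names}
Every short sum $X$ has a \emph{name} $[X]\approx X$ with the following properties. It is a function of $(X,T)$, and this function depends only on the law of $(X,T)$. Moreover, $H([X]\mid Q,T)=o(\log n)$ for every $Q\approx X$, whatever the joint distribution of $Q$ with $(X,T)$.
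\end{lemma}

\begin{proof}
Let $R_n(\omega)$ be the minimum of $H(q(X,T)\mid T)$ over functions $q$ for which $\norm{X+q(X,T)}_T\le\omega$ always holds. It is non-increasing in $\omega$ and is $O(\log n)$. Pass to a subsequence along which $R_n(1/i)/\log n$ converges for every integer $i\ge1$, and let $R$ be the supremum of these limits. Choose $\omega_n\to0$ so slowly that $R_n(\omega_n)/\log n\to R$, and let $P=[X]$ attain $R_n(\omega_n)$. By monotonicity, every sequence $\omega'_n\to0$ satisfies
\begin{equation}\label{eq:plateau}
R_n(\omega_n)\le R_n(\omega'_n)+o(\log n).
\end{equation}

Let $Q\approx X$, and let $\omega\ge\omega_n$ be an upper bound on $\norm{X+Q}_T$ that tends to $0$. Fix the value of $T$ for now. Let $p$ be the law of $P$, and let $m(P)$ be the $p$-measure of the ball of radius $4\omega$ around $P$. The ball of radius $2\omega$ around $Q$ contains $P$ and lies inside the former ball. Encoding $P$ according to $p$ conditioned on the ball around $Q$ gives
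\[
H(P\mid Q)\le H(P)-\E\log(1/m(P)).
\]

Next, draw $P_1,P_2,\dots$ independently from $p$, and let $I$ be the first index with $\norm{P+P_I}_T\le4\omega$. Given $P$, the index $I$ is geometric with mean $1/m(P)$. Hence
\[
\E\log I\le\E\log(1/m(P))\le H(P)=O(\log n).
\]
Fix a sequence $P_1,P_2,\dots$ for which $\E\log I$ is at most its average. Then $P_I$ is a function of $X$ and is within $5\omega$ of $X$. Since $\sum_i i^{-1-\theta}\le1+1/\theta$, we have $H(I)\le(1+\theta)\E\log I+\log(1+1/\theta)$ for every $\theta>0$. Taking $\theta=1/\log n$ gives
\[
H(P_I)\le\E\log(1/m(P))+O(\log\log n).
\]
Combining these bounds and averaging over $T$, we get
\[
H(P\mid Q,T)\le R_n(\omega_n)-R_n(5\omega)+O(\log\log n).
\]
This is $o(\log n)$ by \eqref{eq:plateau}.
\end{proof}

For short sums $X_1,\dots,X_a$ and a random variable $Z$ that includes $T$, define
\[
h(X_1,\dots,X_a\mid Z)=\lim\frac{H([X_1],\dots,[X_a]\mid Z)}{\log n}.
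\]
We say that one variable \emph{determines} another if the conditional entropy, given $T$, is $o(\log n)$. We have $[X]+[Y]\approx X+Y$, so by Lemma~\ref{lem:names} any two of $[X]$, $[Y]$, $[X+Y]$ determine the third. Names of conditionally independent variables are conditionally independent. Thus $h$ obeys the usual rules for the entropy of group-valued random variables.

We use submodularity in the following form: if each of two tuples $P,P'$ determines $R$, then $h(R)+h(P,P')\le h(P)+h(P')$. Apply this to the pairs $(X+Y,Y')$ and $(X,Y+Y')$, where $X,Y,Y'$ are independent given $Z$. The result is the Kaimanovich--Vershik inequality
\begin{equation}\label{eq:kv}
h(X+Y+Y'\mid Z)-h(Y+Y'\mid Z)\le h(X+Y\mid Z)-h(Y\mid Z).
\end{equation}

\begin{lemma}[From small information to small doubling]\label{lem:bsg}
Let $A,B,C$ be short sums with $A+B+C=0$ and $h(A\mid Z)=h(B\mid Z)=h(C\mid Z)=a$. Let $D\approx C$, and write $h(A\mid D,Z)=a-I$. If $A_1,A_2$ are copies of $A$ that are independent given $(D,Z)$, then
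\[
h(A_1+A_2\mid D,Z)-h(A\mid D,Z)\le3I.
\]
\end{lemma}

\begin{proof}
All entropies here are conditioned on $Z$. Take copies $(A_i,B_i,C_i)$, $i=1,2$, that are independent given $(D,Z)$. Since $C_1\approx D\approx C_2$, we have $A_1+A_2\approx B_1+B_2$. By submodularity,
\[
h(A_1+A_2)+h(A_1,A_2,B_1,B_2)\le h(A_1,A_2)+h(B_1,B_2)\le4a.
\]
The four names on the left determine $[C_1]$, and so does $D$. Hence
\[
h(A_1,A_2,B_1,B_2)\ge h(C_1)+h(A_1,A_2\mid D)=a+2(a-I).
\]
Therefore $h(A_1+A_2\mid D)\le h(A_1+A_2)\le a+2I$.
\end{proof}

\subsection{Reducing the Doubling}

Write $S_i=(s(x_1),\dots,s(x_i))$, and call its entries \emph{seeds}. A \emph{context with $i$ seeds} is a random variable $Z_0$ that includes $S_i$ and $T$ and that, given $S_i$, is independent of $(W,x,x_1,\dots,x_j)$. A context remains a context if we append further seeds, or data sampled from it with fresh randomness.

\begin{definition}[Source]
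A \emph{source} over a context $Z_0$ is a pair $(Y,Z)$ sampled from $Z_0$ with fresh randomness, where $Y$ is a short sum and $Z$ is side information. Let $(Y_1,Z_1),(Y_2,Z_2),\dots$ be copies that are independent given $Z_0$. The \emph{entropy}, \emph{doubling} and \emph{distance} of the source are
\begin{align*}
\eta&=h(Y_1\mid Z_1,Z_0),\\
\Delta&=h(Y_1+Y_2\mid Z_1,Z_2,Z_0)-\eta,\\
\rho&=h(x+Y_1\mid Z_1,Z_0)-\eta.
\end{align*}
\end{definition}

The doubling is nonnegative, as one sees by conditioning on $[Y_2]$. The next lemma shrinks it at a proportional cost in the other two parameters.

\begin{lemma}[Decrement]\label{lem:dec}
Given a source with parameters $(\eta,\Delta,\rho)$, there is a source over an extension of its context, with the same seeds and the same $T$, whose parameters satisfy
\[
\eta'\le\eta+\Delta,\qquad\Delta'\le\tfrac67\Delta,\qquad\rho'\le\rho+\tfrac87\Delta.
\]
\end{lemma}

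\begin{proof}
Take four copies of the source. Unless we say otherwise, entropies are conditioned on $\bar Z=(Z_0,Z_1,\dots,Z_4)$. Put
\[
A=Y_1+Y_2,\qquad B=Y_1+Y_3,\qquad C=Y_2+Y_3,\qquad\Sigma=Y_1+Y_2+Y_3+Y_4.
\]
We consider three candidates.

\emph{The sum} is $A$, with side information $(Z_1,Z_2)$. Its entropy is $\eta+\Delta$, and its doubling is $\Delta_+=h(\Sigma)-\eta-\Delta$. By \eqref{eq:kv} its distance is at most $\rho$.

\emph{The fibre} is $Y_1$, with side information $(Z_1,Z_2,[A])$. Its entropy is $h(Y_1,Y_2)-h(A)=\eta-\Delta$. Its distance is at most $h(x+Y_1)-(\eta-\Delta)=\rho+\Delta$. The variables $Y_3$ and $[Y_3+Y_4]$ give a second copy, so its doubling is
\[
\Delta_f=h(B\mid[A],[\Sigma])-(\eta-\Delta).
\]

If $\Delta_+$ or $\Delta_f$ is at most $\frac67\Delta$, we are done. Suppose both are larger.

\emph{The endgame} is $A$, with no side information, over the extended context $(\bar Z,[\Sigma],[C])$. Each of $A,B,C$ is independent of its sum with $\Sigma$. So, given $[\Sigma]$, each of them has entropy
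\[
a=2(\eta+\Delta)-h(\Sigma)=\eta+\Delta-\Delta_+ .
\]
Any two of $[A],[B],[C]$ determine the third. Hence
\[
h(A\mid[C],[\Sigma])=h(B\mid[A],[\Sigma])=\eta-\Delta+\Delta_f=a-I,
\qquad\text{where } I=2\Delta-\Delta_+-\Delta_f<\tfrac27\Delta .
\]
Apply Lemma~\ref{lem:bsg} with $Z=(\bar Z,[\Sigma])$ and $D=[C]$. It shows that the endgame has doubling at most $3I\le\frac67\Delta$. Its entropy is $a-I\le\eta+\Delta$. By \eqref{eq:kv}, its distance is at most
\[
h(x+A)-(a-I)\le\rho+\eta+\Delta-a+I=\rho+2\Delta-\Delta_f\le\rho+\tfrac87\Delta. \qedhere
\]
\end{proof}

\subsection{From Small Doubling to Few Generators}

A source of tiny doubling behaves like a subspace: a few samples generate almost all of it. Adding these samples to $T$ plays the role of passing to a quotient.

\begin{lemma}[Covering]\label{lem:cover}
Fix $\gamma>0$, an integer $p\ge1$, and a source with parameters $(\eta,\Delta,\rho)$. There is an extension $Z_0'$ of its context, with the same seeds, that specifies a set $T'\supseteq T$ with $|T'|\le|T|+O(n^\gamma)$ and
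\[
h'(x\mid Z_0')\le\rho+\frac{\eta/p+\Delta}{\gamma}.
\]
Here $h'$ is defined using $T'$ in place of $T$.
\end{lemma}

\begin{proof}
Let $M=\lceil n^\gamma\rceil$. Given $Z_0$, sample $Z_1,\dots,Z_p$ independently. For each $i$, sample $Y_{i,1},\dots,Y_{i,M}$ independently from the law of $Y$ given $(Z_0,Z_i)$. Let $Z_0'$ consist of $Z_0$, the $Z_i$, and this array. Write each entry of the array as a sum of $O(1)$ elements of $\Phi$, and obtain $T'$ by adding all these elements to $T$.

Choose independent uniform indices $J_1,\dots,J_p\in\{1,\dots,M\}$, and put $B=\sum_iY_{i,J_i}$. This is a sum of $p$ independent copies of the source. Repeated use of \eqref{eq:kv} gives
\begin{equation}\label{eq:growth}
h(B\mid Z_0')\le h(B\mid Z_0,Z_1,\dots,Z_p)\le\eta+p\Delta .
\end{equation}

Let $\omega\to0$ bound $\norm{B+[B]}_T$. Call an entry of the array \emph{covered} if it is within $2\omega$, in $\norm{\cdot}_T$, of a sum of at most $2p-1$ other entries. By symmetry, every entry is uncovered with the same probability $q$.

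Suppose two index tuples $J,J'$ give the same name $[B]$ and $J_i\ne J_i'$. Then $Y_{i,J_i}$ is covered. So on the event that $Y_{i,J_i}$ is uncovered, $J_i$ is a function of $([B],Z_0')$. It follows that $H(J_i\mid[B],Z_0')\le1+(1-q)\log M$. The $J_i$ are independent, so
\[
H([B]\mid Z_0')\ge\sum_{i=1}^pI(J_i;[B]\mid Z_0')\ge p(q\log M-1).
\]
Comparing with \eqref{eq:growth} gives $q\le(\eta/p+\Delta)/\gamma+o(1)$.

Now draw a fresh $Y$ from its law given $(Z_0,Z_1)$. It could take the place of $Y_{1,1}$ in the array. So, outside an event of probability at most $q$, we have $\norm{Y}_{T'}\le2\omega+O(1/\log n)$. Let $Q=x$ on that event, and $Q=[x+Y]$ otherwise. Then $Q\approx x$ with respect to $T'$, and also $[x]\approx x$ with respect to $T'$. By Lemma~\ref{lem:names}, the new name $[x]'$ is determined by $Q$, and also by $[x]$. Conditioning throughout on $Z_0'$, we get
\begin{align*}
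H([x]')&=I([x]';[x+Y])+H([x]'\mid[x+Y])\\
&\le I([x];[x+Y])+H(Q\mid[x+Y])+o(\log n).
\end{align*}
The first term is $(h(x+Y)-h(Y)+o(1))\log n=(\rho+o(1))\log n$. The second is at most $1+q\log n$, because $x\in\Phi$.
\end{proof}

\subsection{Halving the Entropy}

\begin{proof}[Proof of Theorem~\ref{thm:zoom}]
Put $\gamma=2^{-t}$. We show by induction on $i=0,\dots,t$ that there is a context $Z_0$ with $60i$ seeds for which
\[
|T|=O(n^\gamma)\qquad\text{and}\qquad h(x\mid Z_0)\le2^{-i}.
\]
For $i=0$, take $T=\emptyset$.

Given the context for some $i<t$, put $a_m=h(x\mid Z_0,S_{60i+m})$ for $0\le m\le60$. These numbers are non-increasing and lie in $[0,2^{-i}]$. So some $m<60$ has $a_m-a_{m+1}\le2^{-i}/60$.

Let $w=x_{60i+m+1}$ and $Z=(Z_0,S_{60i+m})$. Given $W$ and $Z$, each of $x$, $x+w$ and $w$ is uniform in $W$. Also $s(w)\approx w$. So Lemma~\ref{lem:bsg} applies with $(A,B,C,D)=(x,x+w,w,s(w))$. It shows that a fresh copy of $x$, over the context $(Z,s(w))$, is a source with
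\[
\eta\le1,\qquad\Delta=\rho\le\Delta_0:=2^{-i}/20 .
\]

Apply Lemma~\ref{lem:dec} a constant number of times, until the doubling is at most $\gamma2^{-i}/40$. The doublings that we meet sum to at most $7\Delta_0$. So the final source has entropy at most $2$ and distance at most $\Delta_0+\frac87\cdot7\Delta_0=9\Delta_0$.

Now apply Lemma~\ref{lem:cover} with $p=80\cdot2^i/\gamma$. It gives a new context and a new set $T'$ of size $O(n^\gamma)$ with
\[
h'(x\mid Z_0')\le9\Delta_0+2^{-i}/20=2^{-i-1}.
\]
Appending the remaining seeds up to $S_{60(i+1)}$ cannot increase the entropy. This completes the induction.

At the end, $H([x]\mid Z_0)\le(2^{-t}+o(1))\log n$. Call a value of $[x]$ \emph{heavy} if its probability given $Z_0$ is at least $n^{-40\cdot2^{-t}}$. By Markov's inequality, $[x]$ is heavy with probability at least $1-1/40-o(1)$. For each heavy value, add to $T$ one element of $\Phi$ that has this name. For large $n$ the enlarged set has at most $n^{60\cdot2^{-t}}$ elements. With respect to it, $x$ has norm $o(1)$ whenever $[x]$ is heavy.

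Finally, $Z_0$ is independent of $x$ given $S$. So for each $S$ we may fix the best value of $Z_0$, and let $T(S)$ be the corresponding set. This contradicts the assumption that we started from counterexamples.
\end{proof}

\section{Relating Zoom-Ins to Labelings}\label{sec:alg}

In this section we prove Theorem~\ref{thm:alg}. Let $j=60t$, and let $r<1$ be as in Theorem~\ref{thm:zoom}. Games of bounded size can be solved exhaustively, so we assume that $n$ is large.

\subsection{A Norm from the Relaxation}

Put $L=\lceil n^{60\cdot2^{-t}}\rceil+2\lceil\log^2n\rceil+2$. A solution $\mu$ of the level-$L$ Sherali--Adams relaxation gives a distribution on labelings for each set of at most $L$ vertices, and these distributions have consistent marginals. Let $\varepsilon_e$ be the probability under $\mu$ that $e$ is violated. In time $n^{O(L)}$ we find a solution with $\E_e\varepsilon_e\le\kappa/\log n$.

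Let $G=\bigoplus_vX_v$, and let $\Phi=\bigcup_vX_v\subseteq G$. Give each edge $e$ the length $w_e=\varepsilon_e+1/\log^2n$ and the subspace of relations $R_e=\{\iota_ex+\iota'_ex:x\in X_e\}$. Define
\[
\norm{g}=\min\Big(1,\ \min\Big\{\sum_{e\in A}w_e\ :\ A\subseteq E,\ g\in\sum_{e\in A}R_e\Big\}\Big).
\]
This is a norm. Only sets $A$ with at most $\log^2n$ edges matter, so both $\norm{g}$ and $\norm{g}_T$, for $T\subseteq\Phi$, can be computed in time $n^{O(\log^2n)}$.

For $T\subseteq\Phi$, let $V(T)$ be the set of vertices that own the nonzero forms in $T$.

\begin{lemma}[Short forms are predictable]\label{lem:predict}
Let $|T|\le n^{60\cdot2^{-t}}$, and let $y\in X_u$ satisfy $\norm{y}_T\le1/20$. Then there is a function of the labels of $V(T)$ that equals $\sigma_u(y)$ with probability at least $19/20$ under $\mu$.
\end{lemma}

\begin{proof}
There are sets $B\subseteq T$ and $A\subseteq E$ with $\sum_{e\in A}w_e\le1/20$ and
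\[
y=\sum_{y'\in B}y'+\sum_{e\in A}(\iota_ex_e+\iota'_ex_e)
\]
for some $x_e\in X_e$. Consider the distribution that $\mu$ gives to $u$, $V(T)$ and the endpoints of the edges in $A$. These are at most $L$ vertices. With probability at least $19/20$, all edges in $A$ are satisfied. In that case $\sigma_u(y)=\sum_{y'\in B}\sigma(y')+\sum_{e\in A}c_e(x_e)$.
\end{proof}

We also need two standard sampling procedures.

\begin{fact}[Random partitions \cite{Bar}]\label{fact:part}
There is an absolute constant $C$ with the following property. Given a pseudometric $d$ on at most $n$ points and $r>0$, one can efficiently sample a partition into parts of diameter at most $r$ that separates any two points $y,y'$ with probability at most $C\,d(y,y')\log n/r$.
\end{fact}

\begin{fact}[Correlated sampling \cite{KT}]\label{fact:corr}
Given distributions $D_v$ on a finite set, one can efficiently sample $S_v\sim D_v$ jointly so that $\Pr[S_u=S_v=S]\ge\frac12\min(D_u(S),D_v(S))$ for all $u$, $v$ and $S$.
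\end{fact}

\subsection{The Algorithm}

\begin{mdframed}
\begin{center}\textbf{Zoom-In Rounding}\end{center}
\begin{description}
\item[Given:] an affine game, the solution $\mu$, and the norm defined above.
\item[Operation:]\mbox{}
\begin{enumerate}
\item Partition $\Phi$ by Fact~\ref{fact:part}, with $d(y,y')=\norm{y+y'}$. Let $s$ map each part to one of its elements.
\item Let $W=\iota_eX_e$ for a uniformly random edge $e$. By exhaustive search, find for every $S\in\Phi^j$ a set $T(S)\subseteq\Phi$ of size at most $n^{60\cdot2^{-t}}$ that minimizes $\Pr[\norm{x}_{T(S)}>1/20\mid S]$, in the experiment of Theorem~\ref{thm:zoom}.
\item Let $D_v$ be the law of $(s(y_1),\dots,s(y_j))$ for independent uniform $y_i\in X_v$. Sample $S_v\sim D_v$ for all $v$ by Fact~\ref{fact:corr}.
\item For every $S$, sample a labeling $\tau_S$ of $V(T(S))$ from $\mu$.
\item Independently for every $v$, sample $\sigma_v$ from $\mu$ conditioned on $\tau_{S_v}$.
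\end{enumerate}
\end{description}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The running time is $n^{O(L+j)}$, which is within the stated bound. We estimate the expected value of the output.

Fix $s$ and an edge $e=(u,v)$. Let $P_e$ and $P_e'$ be the laws of $(s(\iota_ex_i))_{i\le j}$ and $(s(\iota'_ex_i))_{i\le j}$, for independent uniform $x_i\in X_e$. The images of $X_e$ have codimension at most $b$, so $D_u\ge2^{-bj}P_e$ and $D_v\ge2^{-bj}P'_e$ pointwise.

Let $F(e,S)$ be the probability that $e$ is violated given $S_u=S_v=S$. By Fact~\ref{fact:corr}, the edge is satisfied with probability at least
\begin{equation}\label{eq:val}
2^{-bj-1}\sum_S\min(P_e(S),P'_e(S))\,(1-F(e,S))
\ \ge\ 2^{-bj-1}\Big(1-d_{TV}(P_e,P_e')-\E_{S\sim P_e}F(e,S)\Big).
\end{equation}

We first bound the total variation distance. We have $\norm{\iota_ex+\iota'_ex}\le w_e$ for all $x\in X_e$, and $\E_ew_e\le2\kappa/\log n$ for large $n$. By Fact~\ref{fact:part}, the average of $d_{TV}(P_e,P'_e)$ over $s$ and $e$ is at most $2jC\kappa/r$. We choose $\kappa$ so that this is at most $1/10$.

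Next we bound $F(e,S)$. Let $q(e,S)$ be the fraction of $x\in X_e$ with $\norm{\iota_ex}_{T(S)}>1/20$. Given $\tau_S$, sample a pair $(\sigma_u',\sigma_v)$ jointly from $\mu$, and sample $\sigma_u$ independently from $\mu$. Then $(\sigma_u,\sigma_v)$ is distributed as in the algorithm. The pair $(\sigma'_u,\sigma_v)$ violates $e$ with probability $\varepsilon_e$.

By Lemma~\ref{lem:predict}, the labels $\sigma_u$ and $\sigma'_u$ differ on $\iota_ex$, for uniform $x\in X_e$, with probability at most $1/10+q(e,S)$. Two distinct linear functionals on $X_e$ differ on half of its elements. Therefore
\[
F(e,S)\le\varepsilon_e+2\big(1/10+q(e,S)\big).
\]
Theorem~\ref{thm:zoom} gives $\E_e\E_{S\sim P_e}q(e,S)\le1/20$ for every $s$. Hence the average of $F$ is at most $3/10+o(1)$.

Substituting these bounds into \eqref{eq:val}, the expected value of the output is at least $2^{-bj-2}$. So the value is at least $2^{-bj-3}$ with probability at least $2^{-bj-3}$. We repeat the rounding a constant number of times and keep the best labeling.
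\end{proof}

\section{Relating 3LIN to Affine Games}\label{sec:red}

In this section we prove Theorem~\ref{thm:red}. We use the following quantitative form of the Inverse Shortcode Hypothesis. A nonempty set of matrices is \emph{$r$-nice} if it is defined by prescribing at most $r$ linear combinations of rows or of columns, in total.

\begin{theorem}[Ellis, Kindler and Lifshitz \cite{EKL}]\label{thm:ekl}
There is an absolute constant $C_1$ with the following property. Let $\mathcal S$ be a nonempty set of matrices of a given shape over $\F_2$. Suppose that $M+B\in\mathcal S$ with probability greater than $2^{-(r-1)}$, where $M\in\mathcal S$ is uniform and $B$ is a uniform matrix of rank one. Then $\mathcal S$ has density at least $2^{-C_1r^2}$ in some $r$-nice set.
\end{theorem}

Fix
\[
r=\lceil\log(8/\delta)\rceil+1,\qquad\alpha=2^{-C_1r^2},\qquad\ell=r+\lceil\log(2/\alpha)\rceil,\qquad k=2^{C_2r\ell},
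\]
where $C_2$ is a large absolute integer. Then $k=2^{O(\log^3(1/\delta))}$.

\subsection{The Construction}

For an equation $e$, let $P_e$ be the set of its four solutions. For a tuple $U=(e_1,\dots,e_k)$ of equations, let $P_U=\prod_iP_{e_i}$, and let $\mathcal A_U$ be the space of affine functions on $P_U$. We view $M\in\F_2^\ell\otimes\mathcal A_U$ both as a matrix with $\ell$ rows and as an affine map
\[
M(z)=c(M)+\sum_iM_i(z_i)\in\F_2^\ell .
\]
Each $M_i$ is defined only up to a constant. We normalize it, and make a record of it, as follows.
\begin{itemize}
\item If $M_i$ is constant, take $M_i=0$ and record nothing.
\item If, up to a constant, $M_i$ is $z_i\mapsto z_i(y)\,a$ for a variable $y$ of $e_i$ and a vector $a\ne0$, take it to be this map and record $(i,y,a)$.
\item Otherwise, make $M_i$ vanish at the first point of $P_{e_i}$ and record $(i,e_i,M_i)$.
\end{itemize}
The \emph{key} of $M$ is the list of these records. The vertices of the game are the keys, and the labels are the elements of $\F_2^\ell$. A labeling $f$ defines tables $F_U(M)=f(\mathrm{key}(M))+c(M)$.

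\begin{mdframed}
\begin{center}\textbf{Shortcode Test}\end{center}
\begin{description}
\item[Given:] the tables $F_U$.
\item[Operation:] Choose $U$, $M$, a nonzero $a\in\F_2^\ell$ and a nonconstant $l\in\mathcal A_U$, all uniformly. Accept if $F_U(M+a\otimes l)-F_U(M)\in\{0,a\}$.
\end{description}
\end{mdframed}

This is an affine 2-to-2 game of size $O_\delta(m^k)$. Given an assignment $z$ to the variables, label each key by the sum of the values of its records at $z$. A record whose equation is violated counts as $0$. Whenever $z$ satisfies all equations in $U$, we get $F_U(M)=M(z)$ and the test accepts. This proves completeness.

\subsection{Soundness}

Suppose that the 3LIN instance has value at most $3/4$ and that some labeling passes the test with probability at least $\delta$.

For $A\in\F_2^{r\times\ell}$, call a set $\{M:AM=Y\}$ a \emph{fibre}. It is a coset of $\ker A\otimes\mathcal A_U$. Put $\theta=2^{-r\ell}\alpha/2$. Call the fibre \emph{good} if there is a $\chi\in\F_2^\ell$, not orthogonal to $\ker A$, such that the function $(-1)^{\langle\chi,F_U\rangle}$ on the fibre has a Fourier coefficient of magnitude at least $\theta$.

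\begin{lemma}[Good fibres]\label{lem:good}
For uniform $U$, $A$ and $M$, the fibre through $M$ is good with probability at least $p_0=2^{-r\ell}\delta^2/32$.
\end{lemma}

\begin{proof}
At least a $\delta/2$ fraction of the tuples $U$ pass with probability at least $\delta/2$. Fix such a $U$. The test always accepts when $l=1$, so we may let $l$ be uniform among all nonzero elements of $\mathcal A_U$. For uniform $\zeta\in\mathcal A_U^*$, the value $\zeta(l)$ is uniform. So for some $\zeta$, the function $F'(M)=F_U(M)+M\zeta$ is unchanged by a random rank-one step with probability at least $\delta/4$.

Call a fibre \emph{dense} if, after adding at most $r$ column constraints, $F'$ takes a single value on at least an $\alpha$ fraction of the resulting nonempty set. Let $\mathcal X$ be the union of the dense fibres. Suppose $\mathcal X$ has measure less than $\delta/16$. Then some level set of $F'$, with $\mathcal X$ removed, retains a rank-one step with probability greater than $\delta/8$. By Theorem~\ref{thm:ekl}, this set meets a dense fibre, which is impossible. So $\mathcal X$ has measure at least $\delta/16$. For each $M\in\mathcal X$, at least one of the $2^{r\ell}$ choices of $A$ gives a dense fibre.

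It remains to show that a dense fibre is good. On the nice set that witnesses density, expand $\mathbf 1[F'=y]=\E_\chi(-1)^{\langle\chi,F'+y\rangle}$. The vectors $\chi$ orthogonal to $\ker A$ contribute at most $2^{r-\ell}\le\alpha/2$. So for some other $\chi$, the function $(-1)^{\langle\chi,F'\rangle}$ has bias at least $\alpha/2$ on the nice set. This set has measure at least $2^{-r\ell}$ in the fibre, and its indicator is an average of signed characters. Since $(-1)^{\langle\chi,M\zeta\rangle}$ is also a character, we obtain a coefficient of magnitude at least $\theta$.
\end{proof}

\paragraph{A two-prover game.}
Put $\lambda=k^{-2/3}$. Choose $U$ uniformly. Obtain $V$ by replacing each equation, independently with probability $\lambda$, by a uniformly chosen variable from it. Define $P_V$ and $\mathcal A_V$ as for $U$, with a factor $\F_2$ for each replaced equation, and let $\pi:P_U\to P_V$ be the projection. Choose $A$ and $M\in\F_2^\ell\otimes\mathcal A_V$ uniformly.

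The first prover receives $(U,A,AM\circ\pi)$ and answers $z\in P_U$. The second receives $(V,A,AM)$ and answers $z'\in P_V$. They win if $\pi(z)=z'$.

Call a coordinate \emph{clean} if its equation was replaced and $AM$ does not depend on it. Given $A$, the coordinates are clean independently, each with probability at least $\lambda2^{-r}$, and this is independent of the equations and variables chosen. Condition on the set of clean coordinates, on $A$, on $AM$, and on all data in the other coordinates. The clean coordinates are then independent copies of the equation-versus-variable game, which has value at most $11/12$. By the parallel repetition theorem \cite{Raz}, the provers win with probability at most
\begin{equation}\label{eq:upper}
\exp\big(-\Omega(\lambda k2^{-r})\big)=\exp\big(-\Omega(k^{1/3}2^{-r})\big).
\end{equation}

\paragraph{A strategy.}
By the definition of keys, $F_V(M):=F_U(M\circ\pi)$ depends only on $V$ and $M$. Given $U$, the $k$ blocks of $M\circ\pi$, taken modulo constants, are independent. Each has $\chi^2$-divergence at most $\lambda^24^\ell$ from uniform. So $M\circ\pi$ is within total variation distance
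\[
\xi=\sqrt{(1+\lambda^24^\ell)^k-1}=O(2^\ell k^{-1/6})
\]
of uniform. For large $C_2$ we have $\xi\le p_0\theta/100$.

Condition on the first prover's input. The conditional law of $M\circ\pi$ is, on average, within $2\xi$ of the uniform law on the corresponding fibre. By Lemma~\ref{lem:good} and Markov's inequality, with probability at least $p_0/2$ this fibre is good and the distance is at most $\theta/4$. Call such inputs \emph{typical}.

The provers use shared randomness to choose a uniform $\chi\in\F_2^\ell$ and, if possible, some $y\in\ker A$ with $\langle\chi,y\rangle=1$. They then act as follows.
\begin{itemize}
\item The first prover picks, if there is one, a linear functional $\Gamma$ on $\ker A\otimes\mathcal A_U$ at which $(-1)^{\langle\chi,F_U\rangle}$ has a Fourier coefficient of magnitude at least $\theta$ on his fibre.
\item The second prover samples a linear functional $\Gamma'$ on $\ker A\otimes\mathcal A_V$, with probability equal to the squared Fourier coefficient of $(-1)^{\langle\chi,F_V\rangle}$ on her fibre.
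\end{itemize}
The identity $F_U(M+y\otimes1)=F_U(M)+y$ forces $\Gamma(y\otimes1)=1$. So the functional $l\mapsto\Gamma(y\otimes l)$ is evaluation at a point of $P_U$, and this point is the first prover's answer. The second prover answers in the same way. They win if $\Gamma'$ is the restriction of $\Gamma$.

On a typical input, $\chi$ witnesses goodness with probability at least $2^{-\ell}$. In that case $(-1)^{\langle\chi,F_U\rangle}$ has correlation at least $\theta/2$ with the character of $\Gamma$ under the conditional law of $M\circ\pi$. This correlation is an average, over $V$ and with signs, of the second prover's coefficients at the restriction of $\Gamma$. By Jensen's inequality, she samples that restriction with probability at least $\theta^2/4$.

The provers therefore win with probability at least $2^{-\ell}p_0\theta^2/8=2^{-O(r\ell)}$, where the implied constant does not depend on $C_2$. For large $C_2$ this contradicts \eqref{eq:upper}. This completes the proof of Theorem~\ref{thm:red}. \qed

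\end{document}
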